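\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\scr}[1]{\mathscr{#1}}
\newcommand{\Om}{\widetilde{\Omega}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\End}{\operatorname{End}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem*{question*}{Question}

\begin{document}
\title{Non-smoothable Ceresa cycles on Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a Jacobian of dimension $g$, a multiple of the subvariety $W_{g-c}$ is homologous to a smooth complete intersection. We prove that if the curve is very general, $c\geq2$ and $g$ is large, then no nonzero multiple of $W_{g-c}$, or of its Ceresa cycle, is algebraically equivalent to a linear combination of smooth subvarieties. For $c=2$ this holds exactly when $g\geq6$.
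\end{abstract}

\maketitle

\section{Introduction}
All varieties in this article are complex, and cycles have rational coefficients unless we say otherwise. Let $X$ be a smooth projective variety. A cycle on $X$ is \emph{smoothable} if it is rationally equivalent to a linear combination of smooth subvarieties. One gets weaker notions by using algebraic or homological equivalence instead.

The question of which cycles are smoothable goes back to Borel and Haefliger \cite{bh}. Following work of Hironaka \cite{hironaka}, Kleiman \cite{kleiman} showed that cycles of dimension $d$ are smoothable when $2d\leq\dim X+1$. Koll\'ar and Voisin \cite{kv} proved that no denominators are needed when $2d<\dim X$.

With integral coefficients, the first counterexample was found by Hartshorne, Rees and Thomas \cite{hrt}, on a Grassmannian. Jacobians are another source of examples. Let $J$ be the Jacobian of a very general curve $C$ of genus $g$, let $\theta$ be its polarization, and let $W_{g-c}\subset J$ be the image of $C^{g-c}$. In \cite{debarre}, Debarre shows that for $g\geq7$ the cohomology class of $W_{g-2}$ is not an integral combination of classes of smooth subvarieties. In \cite{bd}, Benoist and Debarre prove the same for $W_{g-c}$ when $g\geq4c-2$, for infinitely many values of $c$, including $c=2$.

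The obstructions in these articles are congruences, and they disappear when the cycle is replaced by a multiple. Indeed, $c!\,W_{g-c}$ is homologous to $\theta^c$, so rational cohomology gives no obstruction at all. On the other hand, Ceresa \cite{ceresa} proved that for $2\leq c\leq g-1$ the homologically trivial cycle $W_{g-c}-W_{g-c}^-$ is not algebraically trivial (here $W^-:=[-1]^*W$). Thus the above results leave open whether some multiple of $W_{g-c}$ is smoothable, and whether the Griffiths group of $J$ is spanned by combinations of smooth subvarieties. We answer both questions in the negative.

Our main result is the following.
\begin{theorem*}
Let $C$ be a very general curve of genus $g$. Assume that $c=2$ and $g\geq6$, or that $c\geq3$ and $g\geq c(c^2+3)^2$. Then neither $W_{g-c}$ nor $W_{g-c}-W_{g-c}^-$ is algebraically equivalent to a rational linear combination of smooth subvarieties of $J$.
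\end{theorem*}
We have no reason to think that the bound for $c\geq3$ is optimal. The bound for $c=2$ is, and we get
\begin{corollary*}
For a very general curve, $W_{g-2}$ is smoothable if and only if it is smooth, that is, if and only if $g\leq5$.
\end{corollary*}
The cycles $W_{g-c}$ occur as Chern classes of a Picard bundle of rank $g$. The case $c=2$ is deduced from the fact that bundles of small rank cannot do the same.
\begin{theorem*}
Let $C$ be a very general curve of genus $g$ and let $n\geq2$. Assume that $g\geq(n+1)^2$, or that $n=2$ and $g\geq6$. Then $W_{g-2}$ is not algebraically equivalent to a rational linear combination of second Chern classes of vector bundles of rank at most $n$.
\end{theorem*}

For the proofs we deform $C$ to first order, in a direction $u$ along which a large space $K$ of holomorphic forms remains holomorphic. The infinitesimal invariant of Griffiths, Green and Voisin (see \cite{voisinbook}) attaches to a family of cycles of codimension $c$ a tensor
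\[\phi\in\textstyle\bigwedge^{c-1}H^0(C,\omega_C)\otimes\bigwedge^cK^*.\]
We choose $u$ so that the following hold.
\begin{itemize}
\item Modulo the tensors of algebraically trivial cycles, $\phi$ is always a multiple of one fixed tensor. This is proved on a symmetric product of $C$.
\item If the multiple is not zero, then a certain long product of contractions of $\phi$ is not zero.
\end{itemize}
The multiple depends linearly on the cycle. It is nonzero for $W_{g-c}$, by a computation which is essentially due to Collino and Pirola \cite{cp}. For a smooth subvariety, or a bundle of small rank, the long product vanishes because the curvature matrix has too few entries. Here Chern forms are multiplied as tensors, without alternating the holomorphic indices, as in Kapranov's treatment of the Atiyah class \cite{kapranov}. The direction $u$ is constructed in section \ref{se}, using Brill--Noether theory.

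\section{Smooth subvarieties of Jacobians}\label{s2}
Let $c\geq2$ and $g\geq2c$. We say that $C$ is \emph{very general} if its moduli point lies on no proper subvariety of $M_g$ defined over $\overline{\mbb Q}$, and the Hodge group of $J$ is $Sp_{2g}$. Then $C$ satisfies the Brill--Noether and Gieseker--Petri theorems, $J$ is simple, $NS(J)_{\mbb Q}=\mbb Q\theta$, and the Lefschetz components of $H^*(J,\mbb Q)$ are irreducible Hodge structures. We fix such a curve.

Put $V=H^0(C,\omega_C)$. We identify $H^1(J,\scr O)=H^1(C,\scr O)=V^*$, so that
\[H^q(J,\Omega^p_J)=\textstyle\bigwedge^pV\otimes\bigwedge^qV^*,\]
and $\theta$ corresponds to the identity in $V\otimes V^*$. A class $u'\in H^1(C,T_C)=H^0(C,\omega_C^2)^*$ defines a symmetric map $u':V\to V^*$ by $\langle u'\omega,\omega'\rangle=u'(\omega\omega')$. We extend it to a derivation of $\bigwedge V\otimes\bigwedge V^*$ which kills $V^*$. This derivation is the cup product with the Kodaira--Spencer class of the corresponding deformation of $J$. An element $v\in V^*$ is also a vector field on $J$. We write $\iota_v$ for the contraction with $v$, and similarly $\iota_\xi$ for $\xi\in\bigwedge V^*$.

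Let $u\in H^1(C,T_C)$ be the class of an extension
\begin{equation}\label{ext}
0\to\scr O_C\xrightarrow{\ s\ }F\to\omega_C\to0.
\end{equation}
Let $K\subset V$ be the image of $H^0(F)$, that is, the kernel of $u:V\to V^*$. Consider the restriction map
\[\rho:\textstyle\bigwedge V\otimes\bigwedge V^*\to\Lambda:=\bigwedge V\otimes\bigwedge K^*.\]
The operators $u'$ and $\iota_v$ descend to $\Lambda$. Since $u$ is symmetric, we have $\rho\circ u=0$. We continue to write $\theta$ for $\rho(\theta)$. Call an element of $\Lambda$ \emph{closed} if it is killed by every $u'\in H^1(C,T_C)$.

Let $\det:\bigwedge^2F\to\omega_C$ be the isomorphism for which $\det(s,\cdot)$ is the projection in \eqref{ext}. For a linear lifting $\sigma:K\to H^0(F)$ define
\[d_\sigma\in V\otimes\textstyle\bigwedge^2K^*,\qquad d_\sigma(\omega,\omega')=\det(\sigma\omega,\sigma\omega').\]
Any other lifting has the form $\sigma+\lambda s$ with $\lambda\in K^*$, and this changes $d_\sigma(\omega,\omega')$ by $\lambda(\omega)\omega'-\lambda(\omega')\omega$. Hence the $d_\sigma$ form one coset of $\theta K^*$.

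Fix an integer $n\geq2$. We want $u$ to satisfy three conditions.
\begin{enumerate}
\item[(F1)] The map $K\to H^0(\omega_C|_D)$ is surjective for every effective divisor $D$ of degree $c-1$.
\item[(F2)] The space of $u'\in H^1(C,T_C)$ with $u'(K)=0$ has dimension at most one.
\item[(F3)] For every lifting $\sigma$ there are $v\in V^*$ and $\xi_1,\ldots,\xi_n\in\bigwedge^{c-2}V^*$ such that
\[\prod_{i=1}^n\iota_{\xi_i}\iota_v(\theta^{c-2}d_\sigma)\neq0\quad\text{in }\textstyle\bigwedge^{cn}K^*.\]
\end{enumerate}
Proposition \ref{exist} provides such a class in all the cases we need. We now assume that one is given.

\begin{proposition}\label{closed}
For any lifting $\sigma$, the space of closed elements of $\bigwedge^{c-1}V\otimes\bigwedge^cK^*$ is
\[\mbb C\,\theta^{c-2}d_\sigma\oplus\theta^{c-1}K^*.\]
\end{proposition}
\begin{proof}
Elements of $K^*$ are closed, and $\theta$ is closed because each $u'$ is symmetric. Three sections of a bundle of rank two satisfy
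\[\det(e_1,e_2)e_3+\det(e_2,e_3)e_1+\det(e_3,e_1)e_2=0.\]
Taking $e_i=\sigma\omega_i$, projecting to $\omega_C^2$ and applying $u'$, we see that $d_\sigma$ is closed. By (F3) we have $\dim K\geq c$, so multiplication by $\theta^{c-1}$ is injective on $K^*$. Again by (F3), no element of $\theta^{c-2}(d_\sigma+\theta K^*)$ is zero. Thus the displayed sum is direct, has dimension $\dim K+1$, and consists of closed elements. It remains to bound the dimension of the space of closed elements by $\dim K+1$.

Put $r=c-1$ and let $X$ be the $r$-th symmetric product of $C$. We have $H^0(X,\Omega^1_X)=V$, and the cotangent space at $D$ is $H^0(\omega_C|_D)$. So (F1) gives an exact sequence of vector bundles
\begin{equation}\label{eQ}
0\to T_X\to K^*\otimes\scr O_X\to Q\to0.
\end{equation}
The map $\bigwedge^rV\to H^0(X,\omega_X)$ is injective, so we may regard a closed element $\phi$ as a section of $\omega_X\otimes\bigwedge^{r+1}K^*$.

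For $p\in C$ let $e_p\in V^*$ denote evaluation at $p$, in some local coordinate. Evaluation of quadratic differentials at $p$ is a class in $H^1(C,T_C)$ which acts on $\Lambda$ by $e_p\wedge\iota_{e_p}$. At a reduced divisor $p_1+\cdots+p_r$ the value of $\phi$ is $\iota_{e_{p_1}}\cdots\iota_{e_{p_r}}\phi$. Since $\phi$ is closed, this value is killed by exterior product with each $e_{p_i}|_K$. These $r$ vectors are a basis of the fibre of $T_X$, so the value is divisible by their product. Therefore $\phi$ is a section of the subbundle $\omega_X\otimes\bigwedge^rT_X\otimes Q=Q$.

By \eqref{eQ}, the number $h^0(Q)-\dim K$ is at most the dimension of the kernel of
\[H^1(X,T_X)\to K^*\otimes H^1(X,\scr O_X).\]
Kempf \cite{kempf} proved that for a non-hyperelliptic curve the natural map $H^1(C,T_C)\to H^1(X,T_X)$ is an isomorphism. A family of curves and the family of their symmetric products have the same variation of Hodge structure on $H^1$. So the above map is $u'\mapsto u'|_K$, and we conclude by (F2).
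\end{proof}

For a closed element $\phi$ as in the proposition, let $a(\phi)\in\mbb C$ be the coefficient of $\theta^{c-2}d_\sigma$. It does not depend on $\sigma$. If $a(\phi)\neq0$, then $\phi=a(\phi)\theta^{c-2}d_\sigma$ for a suitable $\sigma$.

Next we attach a closed element to a cycle. Suppose we are given finitely many subvarieties, vector bundles, and rational or algebraic equivalences on $J$. These data, together with a base point of $C$, are defined over a finitely generated extension of $\overline{\mbb Q}$. We spread them out over a smooth $\overline{\mbb Q}$-variety $U$ with this function field. We get a family of pointed curves $\scr C\to U$, its Jacobian $\scr J\to U$, the Abel--Jacobi map $j:\scr C\to\scr J$, and a point $o\in U(\mbb C)$ with fibre $C$.

The point $o$ lies in every nonempty open set defined over $\overline{\mbb Q}$, so we may shrink $U$ freely. Since $U$ dominates $M_g$, generic smoothness shows that the Kodaira--Spencer map
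\[\kappa:T_oU\to H^1(C,T_C)\]
is surjective. Choose a disc $\Delta\subset U(\mbb C)$ centred at $o$, with coordinate $t$, such that $\Omega^1_{\scr C_\Delta}|_C$ is the extension \eqref{ext} with $s=dt$.

If $\scr X\to U$ is smooth and projective with fibre $X$ over $o$, put $\Om^p_X:=\Omega^p_{\scr X_\Delta}|_X$. There is an exact sequence
\begin{equation}\label{eOm}
0\to\Omega_X^{p-1}\xrightarrow{\ dt\wedge\ }\Om^p_X\to\Omega^p_X\to0.
\end{equation}
Restricting the cycle class in Hodge cohomology gives a map $\cl:CH^p(\scr X)\to H^p(X,\Om^p_X)$. It is compatible with products, with pullbacks, and with pushforwards along smooth morphisms.

For $X=J$ we get the exact sequence
\[H^{c-1}(\Omega^c_J)\xrightarrow{\ \pm u\ }H^c(\Omega_J^{c-1})\to H^c(\Om^c_J)\to H^c(\Omega^c_J).\]
The map $[m]^*$ acts by $m^{2c-1}$ on the second term and by $m^{2c}$ on the last. Split $H^c(\Om_J^c)$ into its odd and even parts under $[-1]^*$. The odd part is the image of $H^c(\Omega_J^{c-1})$, and $[2]^*$ acts by $2^{2c-1}$ on the odd part and by $2^{2c}$ on the even part.

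For $\scr Z\in CH^c(\scr J)$ write the odd part of $\cl(\scr Z)$ as $dt\wedge\delta$, and define
\[\phi_{\scr Z}:=\rho(\delta)\in\textstyle\bigwedge^{c-1}V\otimes\bigwedge^cK^*.\]
This does not depend on the choice of $\delta$, as $\rho\circ u=0$.

\begin{lemma}\label{lclosed}
The element $\phi_{\scr Z}$ is closed.
\end{lemma}
\begin{proof}
Replacing $\scr Z$ by $(\scr Z-[-1]^*\scr Z)/2$, we may assume that its class in $H^c(\Omega^c_J)$ is zero. Let $L^\bullet$ be the filtration of $\Omega^c_{\scr J}|_J$ with graded pieces $\bigwedge^iT_o^*U\otimes\Omega_J^{c-i}$. The class of $\scr Z$ lifts to $H^c(L^1)$. The image of a lift in $H^c(L^1/L^2)$ is a linear map $\delta_U:T_oU\to H^c(\Omega_J^{c-1})$, and we may take $\delta=\delta_U(\partial_t)$.

The connecting map to $H^{c+1}(L^2/L^3)$ kills $\delta_U$. This map is the cup product with the Kodaira--Spencer class, see \cite[\S5.2]{voisinbook}. So for every $x\in T_oU$ we have
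\[\kappa(x)\cdot\delta_U(\partial_t)=\kappa(\partial_t)\cdot\delta_U(x).\]
The right side is killed by $\rho$. Since $\kappa$ is surjective, the lemma follows.
\end{proof}

We may now define $a(\scr Z):=a(\phi_{\scr Z})$. This is a $\mbb Q$-linear function of $\scr Z$, and $a([-1]^*\scr Z)=-a(\scr Z)$.

An algebraically trivial cycle on $J$ is a sum of cycles $\Gamma_*(z)$, where $z$ is a divisor of degree zero on a smooth projective connected curve $Y$ and $\Gamma\in CH^c(Y\times J)$. We always spread it out by spreading out $Y$, $z$ and $\Gamma$.

\begin{lemma}\label{lalg}
If $\scr Z$ is obtained in this way from an algebraically trivial cycle, then $a(\scr Z)=0$.
\end{lemma}
\begin{proof}
It is enough to treat one term $\Gamma_*(z)$. As $z$ has degree zero, \eqref{eOm} gives $\cl(z)=dt\wedge\zeta$ with $\zeta\in H^1(Y,\scr O_Y)$. Since $dt\wedge dt=0$, we get $\cl(\scr Z)=\pm dt\wedge\Gamma_*(\zeta)$, where
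\[\Gamma_*:H^1(Y)\to H^{2c-1}(J)\]
is the morphism of Hodge structures on the fibre over $o$. Its image has level at most one. The Lefschetz components $\theta^{c-i}H^{2i-1}_{\rm prim}(J)$ are irreducible of level $2i-1$, so the image lies in $\theta^{c-1}H^1(J)$. Thus $\phi_{\scr Z}\in\theta^{c-1}K^*$.
\end{proof}

Represent $\theta$ by a symmetric class in $CH^1(\scr J)$ which is trivial along the zero section. Let $\ell$ be the pullback to $\scr C\times_U\scr J$ of the Poincar\'e class $(p_1+p_2)^*\theta-p_1^*\theta-p_2^*\theta$. Put
\[\gamma_1=\theta,\qquad\gamma_k=p_{2*}(\ell^{k+1})\in CH^k(\scr J)\quad(k\geq2).\]
Then $[2]^*\gamma_k=2^{k+1}\gamma_k$. By \cite[Corollary 3.4]{beauville}, the $k$-th Newton polynomial in $W_{g-1},W_{g-2},\ldots$ is algebraically equivalent to a nonzero multiple of $\gamma_k|_J$. So by Newton's identities, $W_{g-c}$ is algebraically equivalent to the restriction to $J$ of a cycle
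\begin{equation}\label{eW}
\scr W=\frac{\theta^c}{c!}+q\,\theta^{c-2}\gamma_2+\scr R,\qquad q\neq0,
\end{equation}
where $\scr R$ is a combination of monomials in the $\gamma_k$ with at most $c-2$ factors.

\begin{lemma}\label{lW}
We have $a(\scr W)\neq0$.
\end{lemma}
\begin{proof}
The class $\theta^c$ is even. The monomials in $\scr R$ are eigenvectors of $[2]^*$ with eigenvalues at most $2^{2c-2}$, so $\cl(\scr R)=0$. It is therefore enough to show that $\cl(\gamma_2)=dt\wedge\delta$, with $\rho(\delta)$ a nonzero multiple of some $d_\sigma$. This is a version of the adjoint formula of \cite{cp}, and we give a direct proof.

Write $\scr J_\Delta=(\mbb C^g\times\Delta)/(\mbb Z^g+\tau(t)\mbb Z^g)$ and $z=x+\tau y$ with $x,y$ real. Let $(h_{ik})$ be the inverse of $\operatorname{Im}\tau$, and consider the smooth forms
\[\eta_i=dx_i+\sum_k\tau_{ik}dy_k=dz_i-\Big(\sum_k\tau'_{ik}y_k\Big)dt,\qquad
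\epsilon_i=\frac{\sqrt{-1}}{2}\sum_kh_{ik}\bar\eta_k\]
on $\scr J_\Delta$. On $J$ the $\eta_i$ give a basis $\omega_i$ of $V$, and the $\epsilon_i$ give the dual basis of $V^*$.

Up to a nonzero constant, $\tau'(0)$ is the matrix of $u$. So if $\omega=\sum c_i\omega_i$ lies in $K$, then $\sum c_i\eta_i$ restricts to a holomorphic section of $\Om^1_J$. Pulling it back by $j$ defines a lifting $\sigma:K\to H^0(F)$.

The Chern form of the standard metric on the theta bundle is $\sum\eta_i\wedge\epsilon_i$. Hence $\ell$ is represented by
\[\sum_i\big(j^*\eta_i\wedge\epsilon_i+\eta_i\wedge j^*\epsilon_i\big).\]
Each term of its cube is the product of a $3$-form on $\scr C_\Delta$ and a $3$-form on $\scr J_\Delta$. Integrating the first along the fibres gives a multiple of $dt$ if it has type $(2,1)$, and a multiple of $d\bar t$ if it has type $(1,2)$. The latter terms vanish on restriction to $J$. So, up to a nonzero constant,
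\[\delta=\sum_{i,k,l}\Big(\int_C\det(j^*\eta_i,j^*\eta_k)\wedge j^*\epsilon_l\Big)\,\omega_l\otimes\epsilon_i\wedge\epsilon_k.\]
The value of this tensor on $\omega,\omega'\in K$ is
\[2\sum_l\Big(\int_Cd_\sigma(\omega,\omega')\wedge j^*\epsilon_l\Big)\omega_l=2d_\sigma(\omega,\omega').\qedhere\]
\end{proof}

The next lemma turns a polynomial identity for $\cl(\scr Z)$ into a linear one. Products in it are taken in the algebra $H^*(J,S^\bullet\Om^1_J)$, where $S^\bullet$ denotes the symmetric algebra.

\begin{lemma}\label{crit}
Let $\scr Z\in CH^c(\scr J)$. Assume that for all $v\in V^*$ and all $\xi_1,\ldots,\xi_n\in\bigwedge^{c-2}V^*$ we have
\begin{equation}\label{ecrit}
\prod_{i=1}^n\iota_{\xi_i}\iota_v\cl(\scr Z)=0\quad\text{in }H^{cn}(J,S^n\Om^1_J).
\end{equation}
Then $a(\scr Z)=0$.
\end{lemma}
\begin{proof}
Let $dt\wedge\delta$ be the odd part of $\cl(\scr Z)$. Put $\beta_i=\iota_{\xi_i}\iota_v\delta\in H^c(J,\scr O)$ and $\beta=\beta_1\cdots\beta_n$. A contraction with a vector field divides the eigenvalue of $[2]^*$ by $2$. So the $i$-th factor in \eqref{ecrit} is the sum of $\pm dt\cdot\beta_i$, on which $[2]^*$ acts by $2^c$, and a class on which it acts by $2^{c+1}$. Taking the component of the product with eigenvalue $2^{cn}$, we get $dt^n\cdot\beta=0$.

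Filter $S^n\Om^1_J$ by the subbundles $G_i=dt^{n-i}\cdot S^i\Om^1_J$. Then $G_i/G_{i-1}=S^iV\otimes\scr O_J$, and $[2]^*$ acts on $H^q(G_i/G_{i-1})$ by $2^{i+q}$. We have shown that $\beta\in H^{cn}(G_0)$ is the boundary of a class in $H^{cn-1}(G_n/G_0)$. We may take this class in the generalized eigenspace for $2^{cn}$. All the eigenvalues on $H^{cn-1}(G_n/G_1)$ are larger, so the class comes from $H^{cn-1}(G_1/G_0)$. As $G_1\cong\Om^1_J$, this means that $\beta$ is in the image of $u$. Therefore
\[\prod_{i=1}^n\iota_{\xi_i}\iota_v\phi_{\scr Z}=\rho(\beta)=0\]
for all $v$ and $\xi_i$. If $a(\scr Z)\neq0$, then $\phi_{\scr Z}$ is a nonzero multiple of some $\theta^{c-2}d_\sigma$, and this contradicts (F3).
\end{proof}

Now let $Z\subset J$ be a smooth subvariety of codimension $c$, with normal bundle $N$. Spread it out to a subvariety $\scr Z\subset\scr J$ which is smooth over $U$. We will use the following facts.
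\begin{itemize}
\item Since $J$ is simple, $N$ is ample, \cite[Proposition 4.1]{hartshorne}.
\item Consequently the map $H^q(J,\mbb Z)\to H^q(Z,\mbb Z)$ is an isomorphism for $q\leq g-2c$. This is Sommese's Barth--Lefschetz theorem \cite{sommese}, see also \cite{debarre}.
\item If $E$ is an ample bundle of rank $e$ on $Z$ and $i>0$, then $H^q(Z,\omega_Z\otimes\bigwedge^iE)=0$ for $q>e-i$. This is Le Potier's theorem, \cite[Theorem 7.3.5]{pag}.
\end{itemize}

\begin{lemma}\label{linj}
If $k\geq1$ and $k(c+1)\leq g-c$, then the restriction map
\[H^k\big(J,(\Om^1_J)^{\otimes k}\big)\to H^k\big(Z,(\Om^1_Z)^{\otimes k}\big)\]
is injective.
\end{lemma}
\begin{proof}
By Sommese's theorem and Hodge theory, $H^q(J,\scr I_Z)=0$ for $q\leq g-2c$, and in particular for $q=k$. Every tensor power of $\Om^1_J$ is an iterated extension of trivial bundles. So $H^k(J,(\Om^1_J)^{\otimes k})$ injects into $H^k(Z,(\Om^1_J|_Z)^{\otimes k})$.

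From the exact sequence
\[0\to N^*\to\Om^1_J|_Z\to\Om^1_Z\to0\]
we get a resolution $P_k\to\cdots\to P_0$ of $(\Om^1_Z)^{\otimes k}$, in which $P_i$ is a direct sum of copies of $(N^*)^{\otimes i}\otimes(\Om^1_J|_Z)^{\otimes(k-i)}$. It remains to check that $H^{k+i-1}(P_i)=0$ for $1\leq i\leq k$.

The bundle $N^{\otimes i}$ is a direct summand of $\bigwedge^i(N^{\oplus i})$. By Le Potier's theorem and Serre duality,
\[H^q\big(Z,(N^*)^{\otimes i}\big)=0\qquad\text{for }q<g-c-i(c-1).\]
The value $q=k+i-1$ is in this range, because $k+ic\leq g-c$.
\end{proof}

We are ready for the main result of this section.

\begin{theorem}\label{mt}
Let $c\geq3$ and let $C$ be a very general curve of genus $g\geq c(c^2+3)^2$. Then neither $W_{g-c}$ nor $W_{g-c}-W_{g-c}^-$ is algebraically equivalent to a rational linear combination of smooth subvarieties of $J$.
\end{theorem}
\begin{proof}
Put $n=c^2+1$. By proposition \ref{exist} there is a class $u$ satisfying (F1), (F2) and (F3). Suppose that the theorem is false. Spread out the smooth subvarieties and the equivalences involved. After shrinking $U$, one of the cycles $\scr W$ and $\scr W-[-1]^*\scr W$ is equal in $CH^c(\scr J)$ to the sum of a cycle as in lemma \ref{lalg} and a combination of subvarieties which are smooth over $U$. By lemmas \ref{lalg} and \ref{lW}, one of these subvarieties $\scr Z$ has $a(\scr Z)\neq0$. We get a contradiction by checking \eqref{ecrit}.

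For a vector bundle $P$, consider the natural map
\[\Sigma:\big(\textstyle\bigwedge^cP\big)^{\otimes n}\to\big(P\otimes\bigwedge^{c-1}P\big)^{\otimes n}\to S^nP\otimes\big(\bigwedge^{c-1}P\big)^{\otimes n}.\]
We claim that $\Sigma(\cl(\scr Z)^{\otimes n})=0$. The target of $\Sigma$ is functorially a direct summand of $P^{\otimes cn}$, and $cn(c+1)\leq g-c$. So by lemma \ref{linj} it is enough to prove the claim after restriction to the fibre $Z$ of $\scr Z$.

By the self-intersection formula, the restriction of $\cl(\scr Z)$ to $H^c(Z,\Om^c_Z)$ is represented by a constant multiple of $\det\Theta$. Here $\Theta=(\Theta_{ab})$ is the $c\times c$ curvature matrix of a Hermitian metric on the normal bundle of $\scr Z_\Delta$. View elements of $S^n\Om^1_Z$ as polynomial functions of a tangent vector $w$ of $\scr Z_\Delta$, of type $(1,0)$. The value of $\Sigma((\det\Theta)^{\otimes n})$ at $w$ is $\pm(\iota_w\det\Theta)^{\otimes n}$, where the holomorphic parts are tensored and the antiholomorphic parts are wedged. Now
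\[\iota_w\det\Theta=\sum_{a,b}\iota_w\Theta_{ab}\wedge\Theta^{ab},\]
where the $\Theta^{ab}$ are the cofactors. The $\iota_w\Theta_{ab}$ are $c^2$ scalar forms of type $(0,1)$, so any wedge product of $n>c^2$ of them is zero. This proves the claim.

On $J$, contract the factor $S^n\Om^1_J$ with $v^n$ and the $i$-th factor $\Om^{c-1}_J$ with $\xi_i$. Then project from $(\Om^1_J)^{\otimes n}$ to $S^n\Om^1_J$. The claim becomes \eqref{ecrit}, and lemma \ref{crit} gives $a(\scr Z)=0$.
\end{proof}

\begin{question*}
For a general curve, $W_{g-c}$ is smooth when $g\leq2c+1$. For $c\geq3$, what is the smallest genus in which it fails to be smoothable? Is this genus bounded by a linear function of $c$?
\end{question*}

\section{Vector bundles on Jacobians}
In this section $c=2$, and we keep the notation of section \ref{s2}. For a vector bundle $E$ of rank $r$, put $\disc(E)=2rc_2(E)-(r-1)c_1(E)^2$. The argument of theorem \ref{mt} can be sharpened for bundles on $J$, because of the presence of vector fields. The algebraic identity behind the next lemma is the relation $(\tr xy)^r=0$ for traceless anticommuting odd matrices, which appears in \cite{cdsw}.

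\begin{lemma}\label{ltrace}
Let $\scr E$ be a vector bundle of rank $r$ on $\scr J$, and let $v\in V^*$. Then
\[\big(\iota_v\cl(\disc\scr E)\big)^r=0\quad\text{in }H^{2r}(J,S^r\Om^1_J).\]
\end{lemma}
\begin{proof}
Extend $v$ to a holomorphic vertical vector field on $\scr J_\Delta$. Choose a Hermitian metric on $\scr E$ over $\scr J_\Delta$. Let $\nabla'+\bar\partial$ be the induced connection on $\End\scr E$, and let $\Theta$ be the trace-free part of the curvature of $\scr E$. The form $\iota_v\Theta$ is $\bar\partial$-closed, and $\bar\partial\nabla'+\nabla'\bar\partial=[\Theta,\cdot\,]$. Therefore
\begin{equation}\label{ecomm}
[\Theta,\iota_v\Theta]=\bar\partial(\nabla'\iota_v\Theta).
\end{equation}

Put $E=\scr E|_J$. The forms $\iota_v\Theta$ and $\Theta$ define classes
\[x\in H^1(J,\End E),\qquad y\in H^1(J,\End E\otimes\Om^1_J)\]
with $\tr x=\tr y=0$. In the algebra $H^*(J,\End E\otimes S^\bullet\Om^1_J)$, equation \eqref{ecomm} says that $xy+yx=0$. Contracting this with $v$ gives $x^2=0$. So every word in $x$ and $y$ which contains $x$ twice is zero.

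The class $\cl(\disc\scr E)$ is represented by a constant multiple of $\tr(\Theta\wedge\Theta)$. Its contraction with $v$ is a multiple of $\tr(xy)$, so we have to show that $\tr(xy)^r=0$.

Since $\bigwedge^{r+1}E=0$, any $r+1$ local sections of $\End E$ satisfy the multilinear identity
\[\sum_{\pi\in\mathfrak S_{r+1}}\operatorname{sgn}(\pi)\prod_{(i_1\ldots i_k)}\tr(A_{i_1}\cdots A_{i_k})=0,\]
where the product runs over the cycles of $\pi$. The same identity holds, with Koszul signs, for cohomology classes. Apply it to $x$, $y$ and $r-1$ copies of $xy$. A term is zero if one of its cycles contains two entries other than $y$. It is also zero if $\pi$ fixes the entry $x$. The only remaining permutation is the transposition of $x$ and $y$, and its term is $\pm\tr(xy)^r$.
\end{proof}

\begin{theorem}\label{tvb}
Let $C$ be a very general curve of genus $g$ and let $n\geq2$. Assume that $g\geq(n+1)^2$, or that $n=2$ and $g\geq6$. Then neither $W_{g-2}$ nor $W_{g-2}-W_{g-2}^-$ is algebraically equivalent to a rational linear combination of second Chern classes of vector bundles of rank at most $n$.
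\end{theorem}
\begin{proof}
By proposition \ref{exist} there is a class $u$ satisfying (F1), (F2) and (F3). Since $NS(J)_{\mbb Q}=\mbb Q\theta$, the class $c_2(E)$ is algebraically equivalent to a combination of $\disc(E)$ and $\theta^2$. Suppose that the theorem is false. After spreading out, one of the cycles $\scr W$ and $\scr W-[-1]^*\scr W$ is equal to
\[q_0\theta^2+\sum_iq_i\disc(\scr E_i)+\scr Z,\]
where the $\scr E_i$ have rank at most $n$ and $\scr Z$ is as in lemma \ref{lalg}. We have $a(\theta^2)=0$, because $\theta^2$ is even, and $a(\scr Z)=0$. By lemmas \ref{ltrace} and \ref{crit}, $a(\disc\scr E_i)=0$. This contradicts lemma \ref{lW}.
\end{proof}

We pass from bundles to subvarieties by means of the Barth--Lefschetz theorem and the Serre construction, as in \cite{debarre} and \cite{bd}.

\begin{theorem}\label{tc2}
Let $C$ be a very general curve of genus $g\geq6$. Then neither $W_{g-2}$ nor $W_{g-2}-W_{g-2}^-$ is algebraically equivalent to a rational linear combination of smooth subvarieties of $J$.
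\end{theorem}
\begin{proof}
Let $Z\subset J$ be smooth of codimension two. By Sommese's theorem, $H^q(J,\mbb Z)\to H^q(Z,\mbb Z)$ is an isomorphism for $q\leq2$. By Hodge theory and the exponential sequence, $\operatorname{Pic}J\to\operatorname{Pic}Z$ is an isomorphism. So $\det N=L|_Z$ for some line bundle $L$ on $J$. As $N$ is ample, the class of $L$ is a positive multiple of $\theta$, and hence $H^2(J,L^{-1})=0$. Under these two conditions, $Z$ is the zero scheme of a section of a bundle $E$ of rank two, \cite[Theorem 1.1]{arrondo}. Thus $[Z]=c_2(E)$, and we apply theorem \ref{tvb} with $n=2$.
\end{proof}

\begin{corollary}
For a very general curve of genus $g\geq2$, the cycle $W_{g-2}$ is smoothable if and only if $g\leq5$.
\end{corollary}
\begin{proof}
The singular locus of $W_{g-2}$ is $W^1_{g-2}$, which is empty exactly when $g\leq5$. For $g\geq6$ use theorem \ref{tc2}.
\end{proof}

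\section{Choosing the deformation}\label{se}
We use the following results on a general curve, for which we refer to \cite[Chapter V]{acgh} and \cite{gieseker}.
\begin{itemize}
\item Let $g-d+r\geq0$. The variety $W^r_d$ is empty if $g-(r+1)(g-d+r)$ is negative, and otherwise it is nonempty of this dimension.
\item For every line bundle $A$, the Petri map $H^0(A)\otimes H^0(\omega_C\otimes A^{-1})\to V$ is injective.
\end{itemize}
For a globally generated bundle $F$ on $C$, let $M_F$ be the kernel of $H^0(F)\otimes\scr O_C\to F$.

\begin{lemma}\label{lAB}
Let $m,m'\geq2$ with $mm'\leq g$. There are line bundles $A$ and $B$ with $A\otimes B=\omega_C$, $h^0(A)=m$ and $h^0(B)=m'$, such that the following hold.
\begin{enumerate}
\item Both $A$ and $B$ are globally generated. Each of them either has exactly two independent sections, or maps $C$ birationally onto its image.
\item If $m'>(k-1)(m+1)+k$, then $H^0(B)\to H^0(B|_D)$ is surjective for every effective divisor $D$ of degree $k$.
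\item $h^0(M_A^*)\leq m$ and $h^0(M_B^*)\leq m'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e=g-1+m-m'$. Let $A$ be a general point of $W^{m-1}_e$, which has dimension $g-mm'$, and put $B=\omega_C\otimes A^{-1}$. Since $W^m_e$ has smaller dimension, $h^0(A)=m$ and $h^0(B)=m'$.

If $H^0(B)\to H^0(B|_D)$ is not surjective, then $A(D)\in W^m_{e+k}$. The bundles $A$ for which such a $D$ exists form a set of dimension at most
\[g-(m+1)(m'+1-k)+k.\]
Under the hypothesis of (2) this is less than $g-mm'$, which proves (2). Taking $k=1$, we see that $B$ is globally generated, and by symmetry so is $A$.

Let $L$ be one of $A$ and $B$. Suppose that $h^0(L)\geq3$ and that the map defined by $L$ is not birational. Its image is a rational curve, because $J$ is simple. So $L=P^{d}$, with $d\geq2$ and $P$ the pullback of $\scr O_{\mbb P^1}(1)$. Since $L$ is special, $\omega_C\otimes P^{-2}$ has a nonzero section. By the base point free pencil trick, this contradicts the injectivity of the Petri map of $P$. This proves (1).

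For (3) we use the filtration of $M_L$ due to Green and Lazarsfeld, see \cite{sampling}. If $L$ and $L(-p)$ are globally generated, the snake lemma gives an exact sequence
\[0\to M_{L(-p)}\to M_L\to\scr O_C(-p)\to0,\]
and so $h^0(M_L^*)\leq h^0(M^*_{L(-p)})+1$. By (1) and the general position theorem \cite[Chapter III, \S1]{acgh}, we can subtract $h^0(L)-2$ general points one after the other without creating base points. We are left with a base point free pencil $P$, for which $M_P^*=P$. Hence $h^0(M_L^*)\leq h^0(L)$.
\end{proof}

\begin{lemma}\label{lF2}
Let $A$ and $B$ be as in lemma \ref{lAB}. Let $0\to A\to F\to B\to0$ be an extension such that $H^0(F)\to H^0(B)$ is surjective. Then a general section $s$ of $F$ defines an extension \eqref{ext}. For this extension, $K$ generates $\omega_C$ and (F2) holds.
\end{lemma}
\begin{proof}
The bundle $F$ is globally generated, of rank two and determinant $\omega_C$. So a general section vanishes nowhere, and $K$ generates the quotient $\omega_C$. The exact sequence $0\to M_A\to M_F\to M_B\to0$ shows that
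\[h^0(M_F^*)\leq m+m'=\dim K+1.\]
On the other hand, $M_F$ is isomorphic to the kernel of $K\otimes\scr O_C\to\omega_C$. Dualizing, we get
\[0\to T_C\to K^*\otimes\scr O_C\to M_F^*\to0.\]
Thus the kernel of $H^1(T_C)\to K^*\otimes H^1(\scr O_C)$ has dimension $h^0(M_F^*)-\dim K\leq1$.
\end{proof}

In the second case below we use the extensions studied by Voisin \cite{voisinwahl} and Mukai \cite{mukai}.

\begin{proposition}\label{exist}
There is a class $u$ satisfying (F1), (F2) and (F3) in each of the following cases.
\begin{enumerate}
\item $c=2$ and $g\geq(n+1)^2$.
\item $c=n=2$ and $g\geq6$.
\item $3\leq c\leq n$ and $g\geq c(n+2)^2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We always take $F$ and $s$ as in lemma \ref{lF2}, so (F2) holds. When $c=2$, that lemma also gives (F1). In this case, for (F3) it is enough to show that for every hyperplane $S\subset H^0(F)$ there is a $v\in V^*$ such that the alternating form $v\circ\det$ has rank at least $2n$ on $S$.

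\vskip 2mm
(1) Take $m=m'=n+1$ and $F=A\oplus B$. The map $\det$ vanishes on $\bigwedge^2H^0(A)$ and on $\bigwedge^2H^0(B)$, and it is the Petri map on $H^0(A)\otimes H^0(B)$. As the Petri map is injective, we can choose $v$ so that $v\circ\det$ is nondegenerate on $H^0(F)$. Its restriction to any hyperplane then has rank $2n$.

\vskip 2mm
(2) Take $m=2$ and $m'=3$, so that $B$ has degree $g$. We have $\operatorname{Ext}^1(B,A)=H^0(B^2)^*$ and $H^1(A)=H^0(B)^*$. The boundary map $H^0(B)\to H^1(A)$ of an extension is zero if and only if its class vanishes on the image of $S^2H^0(B)$ in $H^0(B^2)$. Since
\[h^0(B^2)=g+1>6=\dim S^2H^0(B),\]
there is a nonsplit extension $F$ with this property. It has $h^0(F)=5$.

Let $S\subset H^0(F)$ have dimension four, and suppose that all the forms $v\circ\det$ have rank at most two on $S$. They form a linear subspace of the Pl\"ucker quadric in $\bigwedge^2S^*$. Therefore they either all vanish on a common hyperplane of $S$, or all have a common nonzero vector in their kernels. In both cases there is a subspace $S_0\subset S$ of dimension three which generates a subsheaf $L\subset F$ of rank one.

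Since $h^0(A)=2$, the map $L\to B$ is nonzero, and hence injective. So $S_0$ maps isomorphically onto $H^0(B)$. As $B$ is globally generated, $L\to B$ is an isomorphism. This splits the extension, a contradiction.

\vskip 2mm
(3) Take $m=n+2$, $m'=cm$ and $F=A\oplus B$. Write $s=(s_A,s_B)$, so that
\[K=s_AH^0(B)+s_BH^0(A).\]
By the general position theorem, the divisor of $s_A$ is reduced and any $m-1$ of its points impose independent conditions on $H^0(A)$. The section $s_B$ vanishes at none of these points.

Let $D$ be effective of degree $c-1$, and let $D'$ be its greatest common divisor with the divisor of $s_A$. Then $s_BH^0(A)$ surjects onto $H^0(\omega_C|_{D'})$. We have $cm>(c-2)(m+1)+c-1$, so lemma \ref{lAB}(2) applies with $k=c-1$. It shows that $s_AH^0(B)$ surjects onto the kernel of $H^0(\omega_C|_D)\to H^0(\omega_C|_{D'})$. This proves (F1).

Using the injectivity of the Petri map, choose $v$ so that $v\circ\det$ has rank $2m$ on $H^0(F)$. Put $K'=K\cap\ker v$, and let $\sigma$ be any lifting. The subspace $\sigma(K')$ has codimension at most two in $H^0(F)$. So the restriction $\alpha\in\bigwedge^2K'^*$ of $\iota_vd_\sigma$ has rank at least $2m-4=2n$, that is, $\alpha^n\neq0$. The linear form $\iota_v\theta$ vanishes on $K'$. Hence, for $\xi\in\bigwedge^{c-2}V^*$,
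\[\iota_\xi\iota_v(\theta^{c-2}d_\sigma)\big|_{K'}=\pm(c-2)!\;\xi|_{K'}\wedge\alpha.\]
Finally, $\dim K'\geq(c+1)m-2\geq cn$. So there are $(c-2)n$ linear forms on $K'$ whose exterior product with $\alpha^n$ is nonzero. Extend them to $V$ and group them into $n$ products $\xi_1,\ldots,\xi_n$ of $c-2$ factors each. These satisfy (F3).
\end{proof}

\end{document}
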